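\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pall}{\mathcal{P}_{\mathrm{all}}}
\newcommand{\Pden}{\mathcal{P}_{\mathrm{den}}}
\newcommand{\Pbin}{\mathcal{P}_{\mathrm{bin}}}
\newcommand{\Pgau}{\mathcal{P}_{\mathrm{gau}}}
\newcommand{\BDD}{\mathrm{BDD}}
\newcommand{\SUB}{\mathrm{SS}}

\title{The Computational Price of the Oracle Property\\ in Multi-Index Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With a cross-validated bandwidth matrix, the Nadaraya--Watson estimator of a multi-index regression function converges at a rate that depends on the number $m$ of indices and not on the number $p$ of covariates. This oracle property belongs to the global minimizer of a nonconvex criterion. In this article we ask how much of it survives when the estimator has to be computed. We fix $p$ and allow any estimator that runs in time $O(n^\tau)$. For links of smoothness $\beta$ and bounded design densities, we show that the best worst-case mean squared error is $n^{-\gamma}$ with $\gamma$ of order $\beta\tau(\log p)/p$, for $p\ge36$ and $2\le\tau\le\sqrt p/(m+\beta)$. The lower bound on the error assumes that a standard worst-case lattice problem takes exponential time on a quantum computer. It holds for one index, uniform covariates, and binary or Gaussian responses. A classical assumption on subset sum gives it up to a logarithmic factor. The matching upper bound is unconditional, and for fixed $\tau$ it needs no design density. Under the lattice assumption, index structure therefore lowers the effective dimension only from $p$ to order $p/(\tau\log p)$, and any bandwidth selector with the oracle property needs time $n^{\Omega(p/\log p)}$.
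\end{abstract}

\section{Introduction}

Let $(X_i,Y_i)$, $i=1,\dots,n$, be independent copies of a pair $(X,Y)$ with $X\in\R^p$, and let $\psi(x)=E[Y|X=x]$. For a positive semidefinite matrix $H$, the Nadaraya--Watson estimator with Gaussian kernel is
\begin{equation}\label{nw}
\psi_H(x)=\frac{\sum_{i=1}^n Y_i\exp\{-(X_i-x)^\top H(X_i-x)\}}{\sum_{i=1}^n \exp\{-(X_i-x)^\top H(X_i-x)\}}.
\end{equation}
If all we know is that $\psi$ has $\beta$ bounded derivatives, the minimax mean squared error is of order $n^{-2\beta/(2\beta+p)}$ (Stone, 1982). Conn and Li (2017) showed that \eqref{nw} escapes this curse of dimensionality when $\psi(x)=\phi(Tx)$ for an $m\times p$ matrix $T$ and a Lipschitz link $\phi$. If $H$ minimizes a cross-validation criterion, the error is $n^{-2/(m+2)}$ up to a logarithmic factor, as though $T$ were known.

Their theorem concerns a global minimizer. Their implementation uses gradient descent, and they left global minimization as a problem for future work. Other rate-optimal procedures search a grid of directions whose size is $n$ raised to a power proportional to $p$ (Ga\"iffas and Lecu\'e, 2007). One would like to know whether better optimization, or a different estimator, can deliver the oracle rate at a cost such as $n^2$ or $n^{10}$, with a constant factor that may depend on $p$ in any way.

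In this article we show that, under a standard assumption on lattice decoding, this is impossible. We also determine what can be delivered. Theorem \ref{main} states that the best error attainable in time $O(n^\tau)$ is $n^{-\gamma}$ with
\begin{equation}\label{headline}
\gamma\asymp\frac{\beta\,\tau\log p}{p}
\end{equation}
for $p\ge36$ and $2\le\tau\le\sqrt p/(m+\beta)$. The implied constants do not depend on $p$, $m$, $\beta$ or $\tau$. Without index structure the exponent is about $2\beta/p$. At a fixed computational budget, the structure is thus worth a factor of order $\log p$ in the exponent and no more.

The lower bound uses the single-index functions $\mu\cos(2\pi\xi\cdot x)$, with $\xi\in\{0,\dots,Q\}^p$ and $\mu$ of order $Q^{-\beta}$. Even when $p$ is fixed, $\xi$ carries many bits if $Q$ is large. We show that an estimator able to find $\xi$ can decode lattices of high dimension $N$. The usual lattice reductions would need $Q^p\ge N^{cN}$, which forces $p$ to grow. Because regression tolerates a very weak signal, we can work with $Q^p=p^{O(N)}$, and this is the source of the factor $\log p$. In the upper bound the same factor is the number of times that observations can be paired and differenced before the signal is lost.

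Section 2 defines the models and states the results. Section 3 discusses earlier work and the limits of the results. Section 4 collects auxiliary lemmas, and Section 5 proves the theorems.

\section{Main Results}

\subsection{Preliminaries}

\subsubsection{Optimality Criteria under a Time Constraint}

Fix integers $1\le m\le p$ and $\beta\ge1$, and a constant $B\ge2$. Let $\mathcal F$ consist of the functions $\psi(x)=\phi(Tx)$, where $T$ is an $m\times p$ matrix with orthonormal rows and the partial derivatives of $\phi$ of order $0,\dots,\beta-1$ are bounded by $1$ and $1$-Lipschitz. The case $\beta=1$ is that of a bounded Lipschitz link. We use four classes of distributions.
\begin{itemize}
\item $\Pall$: $X\in[0,1]^p$, $\psi\in\mathcal F$ and $E[Y^2|X]\le B$.
\item $\Pden$: in addition, $X$ has a density bounded by $B$.
\item $\Pbin$: $X$ is uniform on $[0,1]^p$, $\psi\in\mathcal F$ depends on a single index, and $Y\in\{-1,1\}$.
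\item $\Pgau$: $X$ and $\psi$ are as in $\Pbin$, and $Y-\psi(X)$ is standard normal and independent of $X$.
\end{itemize}
Thus $\Pbin\cup\Pgau\subset\Pden\subset\Pall$.

An estimator is a randomized algorithm, on a random access machine, that reads binary digits of the sample and of a point $x$ and returns $\hat\psi(x)$. The same random bits are used for every $x$. Its running time covers fitting and one evaluation, on any input. We write $\|\cdot\|$ for the Euclidean norm of a vector and for the $L_2$ norm of a function under the law of $X$. An estimator \emph{has exponent $\gamma$ on $\mathcal P$} if
\[
\sup_{P\in\mathcal P}E\|\hat\psi-\psi\|^2=O(n^{-\gamma}),\qquad n\to\infty .
\]
Let $\gamma_\tau(\mathcal P)$ be the supremum of the exponents $\gamma\in[0,1]$ of estimators with running time $O(n^\tau)$. Both the estimator and the constants in $O(\cdot)$ may depend on $p,m,\beta,B$ and $\tau$.

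\subsubsection{Two Decoding Problems}

For a full-rank lattice $L$, let $\lambda(L)$ be the length of a shortest nonzero vector. In \emph{bounded distance decoding}, $\BDD_\alpha$, one is given a basis of any lattice $L\subset\Z^N$ and a point within distance $\alpha\lambda(L)$ of $L$, and must find the nearest lattice point. In \emph{random subset sum}, $\SUB_b$, one is given $a$ and $a\cdot z$ and must find $z$. Here $a$ and $z$ are independent and uniform on $\{0,\dots,2^{bN}-1\}^N$ and $\{0,1\}^N$.

Inputs have length polynomial in $N$, algorithms must succeed with probability at least $2/3$, and $O^*$ hides factors polynomial in $N$. The lower bound will use one of two assumptions.
\begin{itemize}
\item[(A1)] There is $\delta\in(0,1]$ such that, for every constant $\alpha>0$, no quantum algorithm solves $\BDD_\alpha$ in time $O^*(2^{\delta N})$.
\item[(A2)] There is $\delta\in(0,1]$ such that, for every integer $b\ge2$, no classical algorithm solves $\SUB_b$ in time $O^*(2^{\delta N/b})$.
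\end{itemize}
By the reduction of Lyubashevsky and Micciancio (2009), (A1) holds if approximating $\lambda(L)$ within a factor $\sqrt N$ takes exponential quantum time in the worst case. Exponential hardness for polynomial factors is a common premise of lattice cryptography; see Aggarwal et al.\ (2023). Random subset sum goes back as a cryptographic assumption at least to Impagliazzo and Naor (1996). The exponent of the algorithm of Kirchner and Fouque (2015) decays only logarithmically in $b$, so (A2) leaves a wide margin.

\subsection{The Best Rate Attainable in a Given Time}

\subsubsection{A Reduction from Decoding to Regression}

Our first theorem uses neither assumption.

\begin{theorem}\label{red}
There is an absolute constant $C_0$ with the following property. Let $p\ge2\beta$, $J=\lceil p/\beta\rceil$, $\tau\ge1$ and $0<\gamma\le1$, and suppose that
\[
\theta:=C_0\,\frac{\beta\,\tau\log(p/\beta)}{\gamma\,p}\le1 .
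\]
If an estimator with running time $O(n^\tau)$ has exponent $\gamma$ on $\Pbin$ or on $\Pgau$, then
\begin{itemize}
\item[(a)] a quantum algorithm solves $\BDD_{1/(16J)}$ in time $O^*(2^{\theta N})$;
\item[(b)] a classical algorithm solves $\SUB_b$ in time $O^*(2^{\theta N})$, for every integer $b\ge\log_2(28J)$.
\end{itemize}
\end{theorem}

\begin{remark}
The dimension $p$ stays fixed while $N\to\infty$. The estimator need not estimate the index or return a single-index function. Only the ratio $\tau/\gamma$ enters $\theta$, so the obstruction concerns computing time as a function of accuracy, and additional data do not remove it.
\end{remark}

\subsubsection{Estimators That Gain a Factor $\log p$}

The second theorem is also unconditional.

\begin{theorem}\label{alg}
\begin{itemize}
\item[(a)] Let $\tau\ge2$ and $u=p/\{\tau(m+\beta)\}\ge6$. There is an estimator with running time $O(n^\tau)$ and exponent $\beta\tau(\log u)/(40p)$ on $\Pden$.
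\item[(b)] Let $u=p/\{2(m+\beta)\}\ge6$. There is an estimator with running time $O(n)$ and exponent $\beta(\log u)/(20p)$ on $\Pall$.
\end{itemize}
\end{theorem}

\subsubsection{The Optimal Exponent and the Nadaraya--Watson Estimator}

\begin{theorem}\label{main}
\begin{itemize}
\item[(a)] Let $p\ge2\beta$ and $\tau\ge1$, and let $\mathcal P$ be any of the four classes. Under (A1),
\[
\gamma_\tau(\mathcal P)\le\frac{C_0}{\delta}\,\frac{\beta\,\tau\log(p/\beta)}{p}.
\]
Under (A2) the same bound holds with the extra factor $\lceil\log_2(28\lceil p/\beta\rceil)\rceil$.
\item[(b)] Assume (A1), and let $p\ge36$ and $2\le\tau\le\sqrt p/(m+\beta)$. If $\mathcal P$ is $\Pbin$, $\Pgau$ or $\Pden$, then
\[
\frac1{80}\,\frac{\beta\,\tau\log p}{p}\ \le\ \gamma_\tau(\mathcal P)\ \le\ \frac{C_0}{\delta}\,\frac{\beta\,\tau\log p}{p}.
\]
For $\Pall$ the same holds with $\tau$ replaced by $2$ on the left.
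\item[(c)] Assume (A1), and let $\beta=1$, $p\ge2$ and $\tau\ge2$. Let $\hat H$ be any positive semidefinite matrix computed from the data in time $O(n^\tau)$, with entries bounded by a fixed power of $n$. If the risk of $\psi_{\hat H}$ is at most $n^{-2/3+o(1)}$ uniformly over $\Pbin$, then
\[
\tau\ge\frac{2\delta}{3C_0}\,\frac{p}{\log p}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The class $\Pbin$ satisfies the conditions of Theorem 2.2 of Conn and Li (2017) with $m=1$. Part (c) holds equally when $\psi_{\hat H}$ is formed from a training fold, as in that theorem. So under (A1) their minimizer cannot be computed in time $n^{o(p/\log p)}$. Part (a) shows more. Gradient descent with restarts, other criteria and other estimators all have exponents that tend to zero as $p$ grows, unless the exponent of their running time grows almost linearly in $p$.
\end{remark}

\section{Discussion}

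As far as we know, \eqref{headline} is the first determination of the order of the best rate exponent under a time constraint for index models of fixed dimension. Moriyama (2026) studies the statistical effect of large bandwidths in these models. Efficient estimators with dimension-free rates are known under further conditions on the link, the design or the inverse regression (Hristache et al., 2001; Klock et al., 2021; see also Wu and Maggioni, 2026). Theorem \ref{main} shows that smoothness and a uniform design cannot replace such conditions.

The closest lower bounds are those of Song, Zadik and Bruna (2021) for a periodic single-index function with Gaussian covariates. They rest on the continuous learning with errors problem of Bruna et al.\ (2021), and were extended by Gupte, Vafa and Vaikuntanathan (2022). The choice of a cosine link comes from that work. Trade-offs for restricted classes of algorithms appear in Damian et al.\ (2024) and in Latourelle-Vigeant and Misiakiewicz (2026). In all of these results the dimension tends to infinity, so they do not constrain a rate of convergence in $n$ at fixed $p$.

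Our reduction follows the scheme of Regev (2009), which alternates decoding with a quantum sampling step. Trading dimension for modulus is due to Brakerski et al.\ (2013) and Gama et al.\ (2016). The use of exponential-time reductions follows Aggarwal et al.\ (2023) and the lower bound for $k$-SUM of Brakerski, Stephens-Davidowitz and Vaikuntanathan (2021). Towers of lattices appear in Becker, Gama and Joux (2014), random sublattices in Khot (2005), and a reduction from subset sum to noisy linear equations in Kirchner and Fouque (2015). Our rejection step resembles those of Brennan, Bresler and Huleihel (2018). What is new is a tower whose quotients have fixed rank and only $p^{O(N)}$ elements, together with the conversion of the resulting heavily corrupted samples into a standard regression model.

The estimators adapt the elimination method of Blum, Kalai and Wasserman (2003). Part (a) of Theorem \ref{alg} combines it with the sample amplification of Lyubashevsky (2005) and greedy approximation (Barron, 1993); see also Feldman et al.\ (2009) on finding large Fourier coefficients from random examples. Part (b) adapts the distribution-free parity learner of Kalai, Mansour and Verbin (2008).

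The results have limits. Theorem \ref{main} is conditional, since (A1) and (A2) are unproved. We do not use the exponential time hypothesis for satisfiability. A refutation of that hypothesis has been announced (OpenAI, 2026), and we know of no consequence for (A1) or (A2). The lower bound is a worst-case statement, and the hard functions oscillate faster as $n$ grows. The constants are far from sharp, and our estimators improve on Stone's exponent only for very large $p$, so we report no numerical study. Finally, for the full single-index oracle rate a gap remains between $n^{\Omega(p/\log p)}$ and the cost $n^{O(p)}$ of a grid search.

\section{Proofs of Auxiliary Results}

Throughout, $\e(t)=\exp(2\pi it)$ and $\Z_Q=\Z/Q\Z$.

\subsection{Gaussian Measures on Lattices}

Let $L^*=\{\omega:\omega\cdot v\in\Z\text{ for all }v\in L\}$ be the dual lattice. Let $D_{L^*,r}$ be the law on $L^*$ with mass proportional to $\exp(-\pi\|\omega\|^2/r^2)$. By Poisson summation, if $\omega\sim D_{L^*,r}$ then
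\begin{equation}\label{poisson}
E\,\e(\omega\cdot y)=\frac{\sum_{v\in L}\exp(-\pi r^2\|v+y\|^2)}{\sum_{v\in L}\exp(-\pi r^2\|v\|^2)} .
\end{equation}
We also use the packing bound that a ball of radius $R$ in $\R^d$ contains at most $(1+2R/l)^d$ points at mutual distance at least $l$.

\begin{lemma}\label{tail}
Let $L\subset\R^d$ be a lattice, with $d\le N$ and $r\lambda(L)\ge2\sqrt N$. Any translate $L+y$ has at most one point of norm less than $\lambda(L)/2$. The sum of $\exp(-\pi r^2\|x\|^2)$ over its remaining points $x$ is at most $4^{-N}$.
\end{lemma}

\begin{proof}
The first claim is the triangle inequality. For $k\ge1$, at most $(k+2)^N$ points satisfy $k\le 2\|x\|/\lambda(L)<k+1$, and each contributes at most $e^{-\pi k^2N}$. The sum is therefore at most $\{\sum_{k\ge1}(k+2)e^{-\pi k^2}\}^N\le4^{-N}$.
\end{proof}

We quote two known results. First, in polynomial time one can approximate $\lambda(L)$ within a factor $2^{N/2}$, and find a lattice point whose distance from a given target is at most $2^{N/2}$ times the least possible (Lenstra, Lenstra and Lov\'asz, 1982; Babai, 1986). The second is the only quantum ingredient. The error bound in it is the exponentially small error obtained in Regev's proof.

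\begin{lemma}[Regev, 2009, Lemma 3.14]\label{regev}
Let $L\subset\R^N$ be a lattice and $d<\lambda(L)/2$. Suppose a deterministic circuit returns the nearest point of $L$ for every input within distance $d$ of $L$. Then a quantum algorithm, in time polynomial in the input length and the circuit size, outputs a vector whose law is within total variation distance $2^{-c_0N}$ of $D_{L^*,r}$, where $r=\sqrt{N/2}/d$. Here $N$ is large and $c_0\in(0,1]$ is an absolute constant.
\end{lemma}

\subsection{Trigonometric Approximation and Elimination}

For an integer $K\ge1$, put $\Xi=\{-K,\dots,K\}^p$.

\begin{lemma}\label{approx}
For every $\psi\in\mathcal F$ there is a real function $g^*(x)=\sum_{\xi\in\Xi}c_\xi\e(\xi\cdot x/2)$ with
\[
\sup_{[0,1]^p}|g^*-\psi|\le CK^{-\beta},\qquad \sum_\xi|c_\xi|\le CK^m,
\]
where $C$ depends only on $p,m,\beta$.
\end{lemma}

\begin{proof}
Let $\phi_0$ be $\phi$ times a fixed smooth compactly supported function equal to $1$ on the ball of radius $\sqrt p$. Let $\kappa$ be a real Schwartz function on $\R^m$ whose Fourier transform equals $1$ near $0$ and vanishes outside the ball of radius $1/4$. Put $\phi_K=\phi_0*K^m\kappa(K\,\cdot)$. The moments of $\kappa$ of positive order vanish, so Taylor's formula gives $|\phi_K-\phi_0|\le CK^{-\beta}$. The transform $\hat\phi_K$ is bounded by $C$ and supported in the ball of radius $K/4$.

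Let $\chi$ be smooth, equal to $1$ on $[0,1]^p$ and supported in $(-1/2,3/2)^p$. On the latter cube, $\chi(x)\phi_K(Tx)$ has a Fourier series with coefficients
\[
c_\xi=2^{-p}\int\hat\phi_K(\omega)\,\hat\chi(\xi/2-T^\top\omega)\,d\omega,\qquad\xi\in\Z^p .
\]
Since $\hat\chi$ decays faster than any power, $\sum_\xi|c_\xi|\le CK^m$. For $\xi\notin\Xi$ the argument of $\hat\chi$ has norm at least $\|\xi\|/4$, so $\sum_{\xi\notin\Xi}|c_\xi|\le CK^{-\beta}$. Truncate the series to $\Xi$.
\end{proof}

We discretize by random rounding. Let $Q=4K$, and let $\Phi(t)=\sum_{|k|<2K}(1-|k|/2K)\e(kt)\ge0$ be the Fej\'er kernel. To \emph{round} $y\in\R^p$ is to draw $a\in\Z_Q^p$ with independent coordinates and $P(a_i=j)=\Phi(y_i-j/Q)/Q$. Summing over $j$ gives, for $\|\xi\|_\infty\le2K$,
\begin{equation}\label{round}
E\,\e(\xi\cdot a/Q)=\pi_\xi\,\e(\xi\cdot y),\qquad \pi_\xi=\prod_i(1-|\xi_i|/2K).
\end{equation}
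Note that $\pi_\xi\ge2^{-p}$ on $\Xi$.

A \emph{source} $S$ on $\G=\Z_Q^d$ is the law of a pair $(a,w)\in\G\times[-1,1]$ with $P(a=c)\ge1/(2|\G|)$ for every $c$. Write
\[
\hat S(\xi)=E[w\,\e(\xi\cdot a/Q)],\qquad D(S)=|\G|\max_cP(a=c).
\]
Parseval's identity gives $\sum_{\xi\in\G}|\hat S(\xi)|^2\le D(S)$.

Split the coordinates into two blocks, $\G=\G_1\times\G_2$. To \emph{eliminate} $\G_1$, draw $(a,w)$ from $S$, and then draw $(a',w')$ from $S$ conditioned on $a_1'=a_1$. Let $S'$ be the law of $(a_2-a_2',ww')$.

\begin{lemma}\label{elim}
$S'$ is a source on $\G_2$, with $D(S')\le D(S)$ and $\hat S'(\xi_2)\ge|\hat S(\xi_1,\xi_2)|^2$ for all $\xi_1,\xi_2$. From $3W$ independent draws from $S$ one can produce $W$ pairs that coincide with independent draws from $S'$, except with probability $2|\G_1|\exp\{-W/(32|\G_1|)\}$.
\end{lemma}

\begin{proof}
We have
\[
P(a_2-a_2'=c)=\sum_{y\in\G}\frac{P(a=y)}{P(a_1=y_1)}\,P\{a=y+(0,c)\},
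\]
and the ratios sum to $|\G_1|$. This gives both bounds on the probabilities. Next,
\[
\hat S'(\xi_2)=E\big|E[w\,\e(\xi\cdot a/Q)\mid a_1]\big|^2\ge|\hat S(\xi)|^2 .
\]
Finally, match each of the first $W$ draws to the earliest unused later draw with the same first block. With an unlimited supply this gives independent draws from $S'$. Consider a block value of probability $q\ge1/(2|\G_1|)$. By Chernoff's bounds, it occurs at most $3Wq/2$ times among the first $W$ draws and at least that often among the next $2W$, except with probability $2e^{-Wq/16}$. Sum over the block values.
\end{proof}

\section{Appendix: Proofs for Section 2}

\subsection{Finding a Coset with a Regression Estimator}

Assume the hypotheses of Theorem \ref{red}, and let $N$ be large. Constant factors may depend on $p$, $\beta$ and the estimator, but constants implied in exponents are absolute. Taking $C_0\ge3$, we get $2/\gamma\le p/\beta\le J$ from $\theta\le1$. Let $Q$ be an integer with
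\begin{equation}\label{Qrange}
(20J)^{N/p}\le Q\le2(20J^2)^{N/p},
\end{equation}
and put $\mu=(2\pi pQ)^{-\beta}$ and $n=\lceil N\mu^{-2/\gamma}\rceil$. Since $J\ge2$ and $\beta/p\ge1/J$,
\begin{equation}\label{params}
\mu\le e^{-3.6N/J},\qquad Q\le\mu^{-2}\le n,\qquad n\mu^{J+1}\to0,\qquad n^\tau=O^*(2^{C_1\theta N/C_0}),
\end{equation}
with $C_1$ absolute. We choose $C_0$ so large that each of the powers $n^{O(\tau)}$ arising below is $O^*(2^{c_0\theta N/2})$.

The estimator reads only $O(n^\tau)$ digits of its input. Continuous random variables need therefore be generated only to that precision. This costs time $n^{O(\tau)}$ and a negligible error in total variation, and we do not mention it again.

\begin{proposition}\label{coset}
Let $M\subset L\subset\Z^N$ be lattices. Let $\Gamma$ be an $N\times p$ matrix with columns in $L$ such that $k\mapsto\Gamma k$ induces an isomorphism $\Z_Q^p\to L/M$. Suppose that $t=v+z$ with $v\in L$, and that
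\begin{equation}\label{promise}
r\lambda(L)\ge2\sqrt N,\qquad r\|z\|\le\sqrt{N/2}/J .
\end{equation}
Given $\Gamma$, $t$ and $O^*(n^3)$ independent draws from $D_{M^*,r}$, a classical algorithm finds $c\in\Z_Q^p$ with $v-\Gamma c\in M$. It succeeds with probability $1-o(1)$, uniformly in the input, and runs in time $O^*(n^{O(\tau)})$.
\end{proposition}

\begin{proof}
Let $F(y)=E\,\e(\omega\cdot y)$ for $\omega\sim D_{M^*,r}$. By \eqref{poisson}, $F$ is $M$-periodic with values in $[0,1]$. For integers $|j|\le J$ we have $\|jz\|<\lambda(L)/2$. Lemma \ref{tail}, applied to $L+jz$ and to $L$, gives
\begin{equation}\label{F}
\big|F(jz)-e^{-\pi j^2r^2\|z\|^2}\big|\le4^{-N},\qquad\sum_{c\in\Z_Q^p\setminus\{0\}}F(jz+\Gamma c)\le4^{-N}.
\end{equation}

\emph{Step 1: two guesses.} Let $q=\lceil Q/(4pJ)\rceil$. We try each shift $c_*\in\{0,q,\dots,(4pJ-1)q\}^p$, and put $t_*=t-\Gamma c_*$. For one of these,
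\[
t_*\in\Gamma\xi+z+M\quad\text{with }\xi\in\Z^p,\ 0\le\xi_i<Q/(4pJ).
\]
Put $s=2\sqrt N/Q$ and $\sigma^2=r^2\|z\|^2+s^2\|\xi\|^2$. Then $\sigma^2\le3N/(4J^2)$. We also try each multiple $\tilde\sigma^2$ of $n^{-2}$ in $[0,3N/(4J^2)]$. There are $O(Nn^2)$ pairs of guesses. In Steps 2--4 we analyze a pair with the right shift and $|\tilde\sigma^2-\sigma^2|\le n^{-2}$.

\emph{Step 2: covariates.} Draw $\omega\sim D_{M^*,r}$ and, independently, $\zeta\in\R^p$ with density proportional to $\exp(-\pi\|\zeta\|^2/s^2)$. Set
\[
X=\Gamma^\top\omega+\zeta\pmod1,\qquad\varphi=\omega\cdot t_* .
\]
For $|j|\le J$ and $k\in\Z^p$,
\[
E[\e(j\varphi)\,\e(-k\cdot X)]=F\{jz+\Gamma(j\xi-k)\}\,e^{-\pi s^2\|k\|^2}.
\]
These are the Fourier coefficients of the density $f_j$ of the complex measure $E[\e(j\varphi);X\in\cdot\,]$ on $[0,1)^p$.

Apply Lemma \ref{tail} to $Q\Z^p$, with $s$ in place of $r$. The weights $e^{-\pi s^2\|k\|^2}$ sum to at most $2$ over each residue class modulo $Q$. Since $\|j\xi\|<Q/2$, they sum to at most $4^{-N}$ over the points other than $j\xi$ in the class of $j\xi$. With \eqref{F}, this gives
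\begin{equation}\label{fj}
\sup_x\big|f_j(x)-e^{-\pi j^2\sigma^2}\e(j\xi\cdot x)\big|\le4\cdot4^{-N},\qquad|j|\le J .
\end{equation}

\emph{Step 3: responses.} Let $\psi(x)=\mu\cos(2\pi\xi\cdot x)$. It depends on one index, and it lies in $\mathcal F$ because $\mu(2\pi\|\xi\|)^l\le1$ for $0\le l\le\beta$. We simulate a sample with this regression function.

Let $P_*$ be the uniform law on $\{-1,1\}$ in the binary model and the standard normal law in the Gaussian model. The law of a response with mean $\eta$ has density $\sum_{j\ge0}\eta^jh_j(y)$ with respect to $P_*$. In the binary model $h_0=1$, $h_1(y)=y$ and the other $h_j$ vanish. In the Gaussian model $h_j$ is the monic Hermite polynomial of degree $j$, divided by $j!$. In both models the $h_j$ are orthogonal in $L_2(P_*)$ with norms at most $1$, and $|h_j(y)|\le(2N)^j$ for $|y|\le N$ and $j\le J$.

Define the real trigonometric polynomials
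\[
U_j(\varphi)=2^{-j}\sum_{l=0}^j\binom jl e^{\pi\tilde\sigma^2(j-2l)^2}\,\e\{(j-2l)\varphi\},\qquad0\le j\le J .
\]
With $A=\exp\{3\pi N/(4J)\}$, the real exponential factors are at most $A^j$, so $|U_j|\le A^j$. By \eqref{params}, $\mu A\le e^{-N/J}$. Hence
\[
\Lambda(y,\varphi)=1+\sum_{j=1}^J\mu^jh_j(y)U_j(\varphi)\in[0,2]\qquad\text{for }|y|\le N .
\]
Draw $Y\sim P_*$ independently, and accept $(X,Y)$ with probability $\frac12\Lambda(Y,\varphi)1\{|Y|\le N\}$.

By \eqref{fj} and the binomial theorem, the measure $E[U_j(\varphi);X\in\cdot\,]$ has density
\[
\cos^j(2\pi\xi\cdot x)+O(n^{-2}+A^j4^{-N}).
\]
So the sub-probability density of an accepted pair, with respect to $dx\,dP_*(y)$, is
\[
\tfrac12\,1\{|y|\le N\}\Big\{\sum_{j=0}^J\psi(x)^jh_j(y)+O(n^{-2}+4^{-N})\Big\}.
\]
The omitted terms $j>J$ have $L_2(P_*)$ norm at most $2\mu^{J+1}$. In the target model, $P(|Y|>N)\le2e^{-(N-1)^2/2}$. All these errors are $o(1/n)$. Thus $3n$ trials produce $n$ accepted pairs with probability $1-o(1)$, and their joint law is within total variation distance $o(1)$ of a sample from the target model.

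\emph{Step 4: recovering $\xi$.} Run the estimator on this sample and clip its values to $[-\mu,\mu]$. Its risk in the target model is $O(n^{-\gamma})=o(\mu^2)$. So $\|\hat\psi-\psi\|\le\mu/10$ with probability $1-o(1)$.

For $1\le i\le p$ and $0\le k<Q$, let $I_{ik}$ be the squared norm of the projection of $\hat\psi$ onto the span of the characters with $i$th frequency $k$. The corresponding projection of $\psi$ has norm at least $\mu/2$ if $k=\xi_i$, and vanishes otherwise. Hence $I_{ik}\ge0.16\mu^2$ for $k=\xi_i$, and $I_{ik}\le0.01\mu^2$ for other $k$. Moreover
\[
I_{ik}=E\big[\hat\psi(X)\hat\psi(X')\cos\{2\pi k(X_i-X_i')\}\big],
\]
where $X$ is uniform and $X'$ is $X$ with its $i$th coordinate redrawn. By Hoeffding's inequality, $N^2$ such pairs for each $i$ estimate all the $I_{ik}$ within $0.05\mu^2$, with probability $1-o(1)$. This identifies $\xi$, and we record the candidate $c_*+\xi$.

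\emph{Step 5: choosing a candidate.} The guesses give $O(Nn^2)$ candidates, and with probability $1-o(1)$ one of them is correct. We test them as in Aharonov and Regev (2005). By \eqref{F}, $F(t-\Gamma c)$ is at least $e^{-\pi N/(2J^2)}-4^{-N}$ for the correct $c$, and at most $4^{-N}$ for any other. By \eqref{params} the gap exceeds $\mu^{1/4}$. Averages of $\cos\{2\pi\omega\cdot(t-\Gamma c)\}$ over $n\ge\mu^{-2}$ fresh draws estimate all these values within $\mu^{1/4}/3$, with probability $1-o(1)$. We return the candidate with the largest average. The bounds on time and on the number of draws follow by counting.
\end{proof}

\subsection{Proof of Theorem \ref{red}}

\begin{proof}[Proof of (a)]
By trying $O(N)$ values, and keeping the closest lattice point found, we may assume that we know $l$ with $\lambda(L)/2\le l\le\lambda(L)$. Choose a prime $Q$ between $(20J)^{N/p}$ and twice that number. Put
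\[
l_j=(4J)^j\,l,\qquad d_j=(2J)^{j-1}\,l/4,\qquad0\le j\le N .
\]
Since $d_0\ge\lambda(L)/(16J)$, it suffices to decode $L$ up to distance $d_0$.

\emph{A tower of sublattices.} Let $L_0=L$, and let $L_{j+1}$ be the kernel of a uniformly random homomorphism $L_j\to\Z_Q^p$. This map is onto except with probability $Q^{p-N}$. In that case linear algebra gives a matrix $\Gamma$ for the pair $L_{j+1}\subset L_j$.

Suppose $\lambda(L_j)\ge l_j$. By the packing bound, $L_j$ has at most $(1+8J)^N\le(10J)^N$ nonzero vectors shorter than $l_{j+1}$. None lies in $QL_j$, because $Q\ge4J$. So each belongs to $L_{j+1}$ with probability $Q^{-p}\le(20J)^{-N}$. Therefore, with probability $1-o(1)$, all $N$ maps are onto and $\lambda(L_j)\ge l_j$ for all $j\le N$. The lattices have bases of polynomial length, since $Q^NL\subset L_j\subset L$.

\emph{Decoders.} For $j=N,N-1,\dots,0$ we build a deterministic circuit that returns the nearest point of $L_j$ for every input within distance $d_j$. For $j=N$, Babai's algorithm will do, because $2^{N/2}d_N<l_N/2$.

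Suppose the circuit for $L_{j+1}$ has been built. We have $d_{j+1}\le l_j/4<\lambda(L_{j+1})/2$. Lemma \ref{regev} therefore supplies draws from $D_{L_{j+1}^*,r}$ with $r=\sqrt{N/2}/d_{j+1}$; for now, treat them as exact. Then $r\lambda(L_j)\ge2\sqrt N$. Also $r\|z\|\le\sqrt{N/2}/J$ whenever $\|z\|\le d_{j+1}/J=2d_j$. So Proposition \ref{coset} applies to $L_{j+1}\subset L_j$ and to any target within distance $2d_j$ of $L_j$.

Given an input within distance $d_j$ of $L_j$, reduce it modulo a basis of $L_{j+1}$ and round it to a grid of mesh $d_j/N$. This leaves it within distance $2d_j<\lambda(L_j)/2$ of $L_j$, and does not change the coset of its nearest lattice point. Only $2^{N^{O(1)}}$ rounded points are possible. Take a majority vote over polynomially many independent runs of Proposition \ref{coset}, and fix their draws and random bits. By a union bound, the resulting circuit returns the correct coset $c$ for all these points at once, except with probability $2^{-N}$. Now subtract $\Gamma c$ from the original input, apply the circuit for $L_{j+1}$, and add $\Gamma c$ back. As $d_j\le d_{j+1}$, this decodes $L_j$.

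Each circuit calls the preceding one once, so the sizes add, and every circuit has size $O^*(n^{O(\tau)})$. In all we use $O^*(n^3)$ draws. Their inexactness changes the success probability by $O^*(n^32^{-c_0N})=o(1)$. The total time is $O^*(n^{O(\tau)})=O^*(2^{\theta N})$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $R=2^{bN}\ge(28J)^N$ and $L=\{v\in\Z^N:a\cdot v\equiv0\bmod R\}$. By Euclid's algorithm, find $t\in\Z^N$ with $a\cdot t\equiv a\cdot z\bmod R$. Then $t\in L+z$ and $\|z\|\le\sqrt N$.

Comparing volumes, the ball of radius $3J\sqrt N$ contains at most
\[
\{\sqrt{2\pi e}\,(3J+1/2)\}^N\le(14J)^N
\]
integer points. Each nonzero one lies in $L$ with probability at most $3J\sqrt N/R$. So $\lambda(L)\ge3J\sqrt N$ with probability $1-o(1)$. If $p$ does not divide $N$, append fewer than $p$ orthogonal copies of $R\Z$ to $L$, and append zeros to $t$ and $z$. With the new $N$ and $r=1/(\sqrt2J)$, conditions \eqref{promise} hold.

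Compute a triangular basis $u_1,\dots,u_N$ of $L$, with $u_i$ supported on the first $i$ coordinates and $u_{ii}\ge1$. Divide the indices into $p$ consecutive blocks of equal length, and let $q=20J^2$. Put $u_i'=qu_i$ if $i$ begins a block, and $u_i'=qu_i-u_{i-1}$ otherwise. The $u_i'$ form a triangular basis of a lattice $M\subset L$, with $u_{ii}'\ge q$. The quotient $L/M$ is $\Z_Q^p$ with $Q=q^{N/p}$, generated by the last $u_i$ of each block. This $Q$ satisfies \eqref{Qrange}.

We sample $D_{M^*,r}$ by the method of Klein (2000), corrected by rejection as in Brakerski et al.\ (2013). A vector $\omega$ lies in $M^*$ exactly when $u_{ii}'\omega_i+y_i\in\Z$ for all $i$, where $y_i=\sum_{k<i}u_{ik}'\omega_k$. Draw $\omega_1,\omega_2,\dots$ in turn from these one-dimensional grids, with weights $\exp(-\pi\omega_i^2/r^2)$. By Poisson summation, the $i$th normalizing constant is
\[
Z_i=ru_{ii}'\sum_{k\in\Z}e^{-\pi(ru_{ii}'k)^2}\cos(2\pi ky_i)\in ru_{ii}'\,[1-\epsilon,1+\epsilon],\qquad\epsilon=3e^{-200\pi J^2}.
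\]
Accept $\omega$ with probability $\prod_iZ_i/\{ru_{ii}'(1+\epsilon)\}$. An accepted vector has law $D_{M^*,r}$, and the acceptance probability is at least $(1-2\epsilon)^N\ge1/n$.

Proposition \ref{coset} now gives $c$ with $t-\Gamma c\in z+M$. The basis of $M$ is triangular with diagonal entries greater than $1$, and $z\in\{0,1\}^N$. Back substitution therefore recovers $z_N,z_{N-1},\dots,z_1$. The total time is $O^*(n^{O(\tau)})=O^*(2^{\theta N})$.
\end{proof}

\subsection{Proof of Theorem \ref{alg}}

For part (b), set $\tau=2$ in the following choices. Let $\ell\ge1$ be the largest integer with $3\ell^32^\ell\le u$. Then $u<3(\ell+1)^32^{\ell+1}\le96^\ell$, so $\ell\ge(\log u)/5$. Put
\[
K=\lfloor n^{\tau\ell/(16p)}\rfloor,\qquad Q=4K,\qquad V=K^{m+\beta}.
\]
In both parts it suffices to prove that the risk is $O(K^{-2\beta})$. Split the $p$ coordinates into $\ell$ nearly equal blocks, so that $\Z_Q^p=\G_1\times\dots\times\G_\ell$, and let $h=\max_j|\G_j|$. Then
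\begin{equation}\label{sizes}
h=O(n^{\tau/8}),\qquad V^{48\ell^22^\ell}\le n .
\end{equation}

Let $\tilde Y$ be $Y$ clipped to $[-V,V]$, and let $\tilde\psi(x)=E[\tilde Y|X=x]$. Then $|\tilde\psi-\psi|\le B/V$. For large $n$, Lemma \ref{approx} gives $g^*$ with $\sum|c_\xi|\le V/2$ and $\|g^*-\tilde\psi\|=O(K^{-\beta})$. Our estimators are bounded by $V$, and return $0$ if a step fails or the time limit is exceeded. Events of probability $O(1/n)$ thus contribute $O(V^2/n)=O(V^{-2})$ to the risk. Arithmetic with $O(\log n)$ digits is accurate enough, and costs only logarithmic factors.

\begin{proof}[Proof of (a)]
Let $\epsilon=V^{-4}$ and $k=\lceil\tau\ell\rceil$, so that $2\le k\le2\tau\ell$.

\emph{Listing the large coefficients.} For weights $w_1,\dots,w_n\in[-1,1]$, write
\[
\hat w(\xi)=n^{-1}\sum_iw_i\,\e(\xi\cdot X_i/2).
\]
We show how to compute a short list containing every $\xi\in\Xi$ with $|\hat w(\xi)|\ge\epsilon$. Condition on the data and define a source $S$ as follows. With probability $1/2$, output a uniform element of $\Z_Q^p$ and the weight $0$. Otherwise draw $i_1,\dots,i_k$ uniformly with replacement, and output the rounding of $(X_{i_1}+\dots+X_{i_k})/2$ and the weight $w_{i_1}\cdots w_{i_k}$. By \eqref{round},
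\[
\hat S(\xi)=\tfrac12\pi_\xi\,\hat w(\xi)^k,\qquad D(S)\le1+\sum_{\|\xi\|_\infty<2K}|\hat P_n(\xi)|^k,
\]
where $\hat P_n(\xi)=n^{-1}\sum_i\e(\xi\cdot X_i/2)$.

With probability $1-O(1/n)$, every $\hat P_n(\xi)$ in this sum is within $n^{-1/3}$ of its mean $\hat P(\xi)$. Since $X/2$ has density at most $2^pB$, Parseval's identity gives $\sum_\xi|\hat P(\xi)|^2\le2^pB$. Also $K^p\le n^{k/3}$. On that event, for all weights,
\[
D(S)\le D:=1+2^k(2^pB+4^p).
\]

Put $\eta=(2^{-p-1}\epsilon^k)^{2^{\ell-1}}$. For each $j$, eliminate all blocks except $\G_j$. By Lemma \ref{elim}, the resulting source has a coefficient of modulus at least $\eta$ at the $j$th block of every frequency that we seek. Estimate all its coefficients from $W=\lceil h\eta^{-2}\log^2n\rceil$ draws, which require $3^{\ell-1}W$ draws from $S$. Except with probability smaller than any power of $n$, the eliminations succeed and all the errors are at most $\eta/4$. Keep the elements of $\G_j$ whose estimates have modulus at least $3\eta/4$. Their true coefficients have modulus at least $\eta/2$, so there are at most $4D\eta^{-2}$ of them.

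The product of the $\ell$ lists contains every desired frequency, since elements of $\Xi$ are distinct modulo $Q$. By \eqref{sizes}, its size is at most a constant times
\[
\eta^{-2\ell}=O(V^{8\tau\ell^22^\ell})=O(n^{\tau/6}).
\]
A draw from $S$ costs $O(Q)=O(h)$ operations. Forming the list and evaluating $\hat w$ on it thus takes time $(h^2+n)n^{\tau/6+o(1)}$.

\emph{Greedy fitting.} Call the functions $0$, $\pm V\cos(\pi\xi\cdot x)$ and $\pm V\sin(\pi\xi\cdot x)$, for $\xi\in\Xi$, atoms. Their convex hull $\mathcal C$ contains $g^*$. Let $R_n(g)=n^{-1}\sum_i\{\tilde Y_i-g(X_i)\}^2$, and write $\langle\cdot,\cdot\rangle_n$ for the empirical inner product.

Start from $g_0=0$. At step $t$, form the list for the weights $w_i=\{\tilde Y_i-g_t(X_i)\}/(2V)$. Among $0$ and the atoms with listed frequencies, let $f_t$ maximize $\langle w,f\rangle_n$. Set $g_{t+1}=(1-\epsilon)g_t+\epsilon f_t$.

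Every unlisted atom has $\langle w,f\rangle_n\le V\epsilon$. Hence $\langle w,f_t\rangle_n\ge\langle w,g^*\rangle_n-V\epsilon$. Let $\Delta_t=R_n(g_t)-R_n(g^*)$. Convexity gives $2\langle\tilde Y-g_t,g^*-g_t\rangle_n\ge\Delta_t$, so expanding the square yields
\[
\Delta_{t+1}\le(1-\epsilon)\Delta_t+8V^2\epsilon^2 .
\]
After $V^5$ steps, $\Delta_t\le V^2e^{-V}+8V^{-2}\le9V^{-2}$. Let $\hat\psi$ be this iterate. As $V\le n^{1/96}$ and $\tau\ge2$, the total time is $O(n^\tau)$.

For $g\in\mathcal C$, the deviation of $R_n(g)$ from its mean is a convex combination of the deviations of the averages of $(\tilde Y-f)(\tilde Y-f')$, over pairs of atoms $f,f'$. By Hoeffding's inequality, its supremum over $\mathcal C$ has expectation $O(V^2\sqrt{(\log n)/n})=O(V^{-2})$. Therefore
\[
E\|\hat\psi-\tilde\psi\|^2\le\|g^*-\tilde\psi\|^2+O(V^{-2})=O(K^{-2\beta}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of (b)]
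We improve a current fit $g:[0,1]^p\to[-V,V]$ in rounds, using fresh observations in each round. Inner products are now taken under the law of $X$.

Define a source $S_0$ as follows. With probability $1/2$, output a uniform element and the weight $0$. Otherwise take a fresh observation, and output the rounding of $X/2$ and the weight $\{\tilde Y-g(X)\}/(2V)$. Let $S_j$ be the source obtained by eliminating $\G_1,\dots,\G_j$.

Build a table that contains, for each $j\le\ell$ and $c\in\G_j$, an independent draw from $S_{j-1}$ conditioned on its $j$th block being $c$. Each block value has probability at least $1/(2h)$. By Lemma \ref{elim}, $O(h\log^2n)$ observations suffice, except with probability smaller than any power of $n$. We analyze the exact table.

Given $a\in\Z_Q^p$, subtract the entry of level $1$ that matches its first block. From the result subtract the entry of level $2$ that matches its second block, and continue to level $\ell$. Let $\Psi(a)$ be the product of the $\ell$ weights used. If $(a,w)\sim S_0$ is independent of the table, then $w\Psi(a)$ is distributed as the weight under $S_\ell$.

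Let $f(x)$ be $\Psi$ evaluated at the rounding of $x/2$, where the uniform random numbers used for rounding are drawn once and stored. Taking expectations over the table and these numbers, Lemma \ref{elim} gives, for every $\xi\in\Xi$,
\[
E\langle\tilde\psi-g,f\rangle=4V\,E[w\Psi(a)]\ge4V|\hat S_0(\xi)|^{2^\ell}\ge0 .
\]

Put $\nu=V^{-5\cdot2^\ell}$. We claim that, for large $n$,
\begin{equation}\label{weak}
E\langle\tilde\psi-g,f\rangle\ge\nu\{\langle\tilde\psi-g,g^*\rangle-V^{-2}\}.
\end{equation}
This is clear if the right side is not positive. Otherwise some $\xi\in\Xi$ satisfies
\[
\big|E[(\tilde\psi-g)(X)\,\e(\xi\cdot X/2)]\big|\ge V^{-3}.
\]
By \eqref{round}, $|\hat S_0(\xi)|\ge2^{-p-2}V^{-4}\ge V^{-9/2}$. The left side of \eqref{weak} is then at least $4V^2\nu$, while the right side is at most $2V^2\nu$.

Let $\kappa=\nu V^{-2}$, and let the new fit $g'$ be $g+\kappa(f-\nu g)$ clipped to $[-V,V]$. Clipping cannot increase the distance to $\tilde\psi$, and $|f-\nu g|\le2$. By \eqref{weak},
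\begin{align*}
E\|\tilde\psi-g'\|^2&\le\|\tilde\psi-g\|^2-2\kappa\nu\{\langle\tilde\psi-g,g^*-g\rangle-V^{-2}\}+4\kappa^2\\
&\le(1-\kappa\nu)\|\tilde\psi-g\|^2+\kappa\nu\{\|\tilde\psi-g^*\|^2+6V^{-2}\}.
\end{align*}
Starting from $g=0$, after $V^3\nu^{-2}$ rounds the risk is $O(V^2e^{-V}+K^{-2\beta})=O(K^{-2\beta})$.

By \eqref{sizes} there are at most $n^{1/4}$ rounds, and they use $n^{1/2+o(1)}$ observations in all. Each observation requires one evaluation of the current fit, at cost $Qn^{1/4+o(1)}$. Since $Q\le4n^{1/96}$, the total time is $O(n)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Each of the four classes contains $\Pbin$ or $\Pgau$. If an estimator had an exponent above the first bound in (a), then $\theta<\delta$, and Theorem \ref{red}(a) would contradict (A1). If it had an exponent above the second bound, then $\theta<\delta/b$ with $b=\lceil\log_2(28J)\rceil$, and Theorem \ref{red}(b) would contradict (A2).

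In (b), the upper bound follows from (a). For the lower bounds, the quantity $u$ in Theorem \ref{alg} is at least $\sqrt p\ge6$, so $\log u\ge\frac12\log p$.

In (c), $\psi_{\hat H}(x)$ can be evaluated to within $1/n$ in time $n^{1+o(1)}$ once $\hat H$ is known. Hence $\gamma_\tau(\Pbin)\ge2/3$, and (a) gives the claim.
\end{proof}

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Aggarwal, D., Bennett, H., Brakerski, Z., Golovnev, A., Kumar, R., Li, Z., Peters, S., Stephens-Davidowitz, N. and Vaikuntanathan, V. (2023). Lattice problems beyond polynomial time. \emph{STOC}.
\item Aharonov, D. and Regev, O. (2005). Lattice problems in NP $\cap$ coNP. \emph{J. ACM} 52.
\item Babai, L. (1986). On Lov\'asz' lattice reduction and the nearest lattice point problem. \emph{Combinatorica} 6.
\item Barron, A. R. (1993). Universal approximation bounds for superpositions of a sigmoidal function. \emph{IEEE Trans. Inform. Theory} 39.
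\item Becker, A., Gama, N. and Joux, A. (2014). A sieve algorithm based on overlattices. \emph{LMS J. Comput. Math.} 17.
\item Blum, A., Kalai, A. and Wasserman, H. (2003). Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J. ACM} 50.
\item Brakerski, Z., Langlois, A., Peikert, C., Regev, O. and Stehl\'e, D. (2013). Classical hardness of learning with errors. \emph{STOC}.
\item Brakerski, Z., Stephens-Davidowitz, N. and Vaikuntanathan, V. (2021). On the hardness of average-case $k$-SUM. \emph{APPROX/RANDOM}.
\item Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}.
\item Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021). Continuous LWE. \emph{STOC}.
\item Conn, D. and Li, G. (2017). An oracle property of the Nadaraya--Watson kernel estimator for high dimensional nonparametric regression. arXiv:1711.09200.
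\item Damian, A., Pillaud-Vivien, L., Lee, J. D. and Bruna, J. (2024). Computational-statistical gaps in Gaussian single-index models. \emph{COLT}.
\item Feldman, V., Gopalan, P., Khot, S. and Ponnuswami, A. K. (2009). On agnostic learning of parities, monomials, and halfspaces. \emph{SIAM J. Comput.} 39.
\item Ga\"iffas, S. and Lecu\'e, G. (2007). Optimal rates and adaptation in the single-index model using aggregation. \emph{Electron. J. Stat.} 1.
\item Gama, N., Izabach\`ene, M., Nguyen, P. Q. and Xie, X. (2016). Structural lattice reduction: generalized worst-case to average-case reductions and homomorphic cryptosystems. \emph{EUROCRYPT}.
\item Gupte, A., Vafa, N. and Vaikuntanathan, V. (2022). Continuous LWE is as hard as LWE and applications to learning Gaussian mixtures. \emph{FOCS}.
\item Hristache, M., Juditsky, A., Polzehl, J. and Spokoiny, V. (2001). Structure adaptive approach for dimension reduction. \emph{Ann. Statist.} 29.
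\item Impagliazzo, R. and Naor, M. (1996). Efficient cryptographic schemes provably as secure as subset sum. \emph{J. Cryptology} 9.
\item Kalai, A. T., Mansour, Y. and Verbin, E. (2008). On agnostic boosting and parity learning. \emph{STOC}.
\item Khot, S. (2005). Hardness of approximating the shortest vector problem in lattices. \emph{J. ACM} 52.
\item Kirchner, P. and Fouque, P.-A. (2015). An improved BKW algorithm for LWE with applications to cryptography and lattices. \emph{CRYPTO}.
\item Klein, P. (2000). Finding the closest lattice vector when it's unusually close. \emph{SODA}.
\item Klock, T., Lanteri, A. and Vigogna, S. (2021). Estimating multi-index models with response-conditional least squares. \emph{Electron. J. Stat.} 15.
\item Latourelle-Vigeant, H. and Misiakiewicz, T. (2026). Statistical-computational trade-offs in learning multi-index models via harmonic analysis. arXiv:2602.09959.
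\item Lenstra, A. K., Lenstra, H. W. and Lov\'asz, L. (1982). Factoring polynomials with rational coefficients. \emph{Math. Ann.} 261.
\item Lyubashevsky, V. (2005). The parity problem in the presence of noise, decoding random linear codes, and the subset sum problem. \emph{APPROX/RANDOM}.
\item Lyubashevsky, V. and Micciancio, D. (2009). On bounded distance decoding, unique shortest vectors, and the minimum distance problem. \emph{CRYPTO}.
\item Moriyama, T. (2026). On large bandwidth matrix values kernel smoothed estimators for multi-index models. arXiv:2603.03763.
\item OpenAI (2026). The exponential time hypothesis is false. Preprint, github.com/openai/math.
\item Regev, O. (2009). On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM} 56. arXiv:2401.03703.
\item Song, M. J., Zadik, I. and Bruna, J. (2021). On the cryptographic hardness of learning single periodic neurons. \emph{NeurIPS}.
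\item Stone, C. J. (1982). Optimal global rates of convergence for nonparametric regression. \emph{Ann. Statist.} 10.
\item Wu, Y. and Maggioni, M. (2026). The manifold-index model: provably and efficiently avoiding the statistical and computational curse of dimensionality. arXiv:2611.20275.
\end{list}}

\end{document}
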